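\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ithm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}{Question}

\newcommand\dist{\operatorname{d}}
\newcommand\gr{\operatorname{gr}}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}

\begin{document}
\title[Both sides of the growth dichotomy]{Both sides of the growth dichotomy: unimodular random sets and Ramanujan graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K35; 05C81, 37A20, 20F67, 60J50}

\begin{abstract}
Let $C$ be a unimodular random subset of a hyperbolic group, a regular tree or a rank one symmetric space of growth $\lambda$. We show that if the upper growth of $C$ exceeds $\sqrt\lambda$, then its growth exists, and that otherwise almost every horoball meets $C$ in a finite set. The first statement extends a theorem of Ab\'ert, Fraczyk and Hayes on random trees. The second includes the critical case, and proves the conjecture of Benjamini and Kozma that infinite Ramanujan graphs are not Liouville.

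For regular graphs we make the second statement quantitative, using a Hardy inequality for the non-backtracking walk. On an infinite Ramanujan graph, random walk visits short cycles only finitely many times, and we find the optimal tail bound. In a finite Ramanujan graph $G$, typical spheres asymptotically attain the Moore bound at all radii up to $\log_{d-1}|G|-\omega(1)$. If $G$ is not bipartite, the non-backtracking walk has cutoff with a bounded window, with no assumption on the girth.
\end{abstract}

\maketitle

\section{Introduction}

A random rooted graph is \emph{unimodular} when the expected mass leaving the root equals the expected mass arriving there, under every invariant rule for moving mass \cite{AL}. Kaimanovich asked whether such a graph must have an exponential growth rate, and Tim\'ar \cite{Timar} gave a counterexample. Ab\'ert, Fraczyk and Hayes \cite{AFH} then found that a unimodular random tree with degrees at most $d$ does have a growth rate once its upper growth exceeds $\sqrt{d-1}$. For general graphs this is false, even at upper growth $d-1$ \cite{MT}.

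The theorem of \cite{AFH} leaves two matters open. First, its proof needs a connected subtree of the $d$-regular tree $T_d$, and the authors note that it does not appear to extend to the classes of an arbitrary invariant partition. Second, it gives no conclusion at or below the threshold. That side contains the Ramanujan graphs: by the co-growth formula \cite{Grig,Cohen}, an infinite quotient of $T_d$ is Ramanujan exactly when the fibre over a vertex grows at rate at most $\sqrt{d-1}$.

We treat both sides. Let $X$ be a Cayley graph of a non-elementary hyperbolic group, a regular tree, or a rank one symmetric space. Let $\lambda$ be its growth rate, $o$ a base point, and $\nu$ the Patterson--Sullivan measure on $\partial X$. Unimodular random subsets of $X$ are defined in Section \ref{sec:prelim}. They include orbits of discrete groups of isometries, clusters of invariant percolations, and classes of invariant random partitions. Write $\overline{\gr}(C)=\limsup_n|C\cap B(o,n)|^{1/n}$.

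\begin{ithm}\label{thm:main}
Let $C$ be a unimodular random subset of $X$. Almost surely, one of the following holds.
\begin{enumerate}[(a)]
\item $\overline{\gr}(C)>\sqrt\lambda$, and the limit $\lim_n|C\cap B(o,n)|^{1/n}$ exists.
\item $\overline{\gr}(C)\le\sqrt\lambda$, and for $\nu$-almost every $\xi\in\partial X$, every horoball centered at $\xi$ contains only finitely many points of $C$.
\end{enumerate}
\end{ithm}

In case (b) the growth need not exist, by Tim\'ar's example. The proof of (a) follows the idea behind the 2-3 method of \cite{AFH,AFH2}, that symmetric supermultiplicative kernels have almost sure exponents. We apply it to a geometric kernel in place of a random walk, so that neither connectivity nor large deviations are needed.

When $\overline{\gr}(C)<\sqrt\lambda$, part (b) follows from the Borel--Cantelli lemma. Its content is the critical case, where the relevant series can diverge. That case is new already for subgroups. Recall that an infinite $d$-regular graph is \emph{Ramanujan} if its adjacency operator has norm $2\sqrt{d-1}$, the least possible value.

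\begin{ithm}\label{thm:subgroups}
If $H$ is a discrete subgroup of the group acting on $X$ and $\overline{\gr}(Ho)\le\sqrt\lambda$, then the action of $H$ on $(\partial X,\nu)$ is completely dissipative. Moreover:
\begin{enumerate}[(i)]
\item Every infinite Ramanujan graph carries a nonconstant bounded harmonic function, and the non-backtracking walk on it is almost surely eventually geodesic.
\item If a complete manifold is covered by a rank one symmetric space $X$ and has the same bottom of the spectrum as $X$, then it carries a nonconstant bounded harmonic function, and its injectivity radius tends to infinity along almost every geodesic ray.
\end{enumerate}
\end{ithm}

The first assertion of (i) was conjectured by Benjamini and Kozma \cite{BK}. Dissipativity was known under the strict inequality $\overline{\gr}(Ho)<\sqrt\lambda$, see \cite{GKN,CGYZ}. In the other direction, $\overline{\gr}(Ho)>\sqrt\lambda$ was known for invariant random subgroups \cite{GL} and for confined subgroups \cite{CGYZ}. As in \cite{GL}, we turn recurrence at the boundary into many elements of $H$. The threshold cannot be raised: nontrivial normal subgroups of free groups act conservatively \cite{GKN}, and their growth can be arbitrarily close to $\sqrt\lambda$ \cite{Oll}.

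For regular graphs much more can be said. Kesten \cite{Kesten} proved that an infinite Ramanujan Cayley graph is a tree, and Ab\'ert, Glasner and Vir\'ag \cite{AGV} extended this to unimodular random graphs. For an arbitrary infinite Ramanujan graph, Lyons and Peres \cite{LyP} showed that random walk spends a zero proportion of its time on cycles, and that the probability of being on a short cycle tends to zero. We show that these probabilities are summable.

\begin{ithm}\label{thm:cycles}
Let $G$ be an infinite $d$-regular Ramanujan graph, and let $\mathcal C_L$ be the set of vertices on cycles of length at most $L$. The simple random walk $(Z_m)$, started anywhere, satisfies
\[\sum_{m\ge N}\P(Z_m\in\mathcal C_L)\le \frac{K(d,L)}{N}\qquad(N\ge1).\]
In particular, it visits $\mathcal C_L$ only finitely many times.
\end{ithm}

A finite $d$-regular graph is Ramanujan if it is connected and all its eigenvalues other than $\pm d$ have modulus at most $2\sqrt{d-1}$. The same method determines the growth of such graphs. A sphere of radius $t$ has at most $d(d-1)^{t-1}$ points, which is the Moore bound.

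\begin{ithm}\label{thm:moore}
Let $G$ be a $d$-regular Ramanujan graph, finite or infinite. If the ball of radius $R\ge2$ around $o$ induces a tree, then
\[|S(o,t)|\ge\Big(1-\frac{K(d)}{R}\Big)\,d(d-1)^{t-1}\qquad\text{for all }1\le t\le\log_{d-1}|G|-R.\]
\end{ithm}

The rates $1/N$ and $1/R$ in Theorems \ref{thm:cycles} and \ref{thm:moore} are optimal (Proposition \ref{prop:sharp}). Finite Ramanujan graphs converge locally to $T_d$ \cite{AGV}. So along any sequence of them, the spheres around all but $o(|G|)$ vertices attain the Moore bound up to a factor $1-o(1)$, at every radius up to $\log_{d-1}|G|-\omega(1)$. No larger range is possible.

Finally we turn to mixing. Lubetzky and Peres \cite{LuP} proved that the non-backtracking walk on a Ramanujan graph has cutoff with a window of size $O(\log\log|G|)$. Nestoridi and Sarnak \cite{NS} obtained a bounded window when the girth is at least a constant times $\log|G|$. We remove that assumption.

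\begin{ithm}\label{thm:cutoff}
Let $G$ be a finite non-bipartite $d$-regular Ramanujan graph and let $t_*=\lfloor\log_{d-1}|G|\rfloor$. Let $D(t)$ be the total variation distance from uniform of the position at time $t$ of the non-backtracking walk, started at any given vertex. For all $j\ge1$,
\[D(t_*+j)\le \frac{K(d)}{j},\qquad\text{and}\qquad D(t_*-j)\ge1-2(d-1)^{-j}\quad\text{if }j<t_*.\]
\end{ithm}

Theorems \ref{thm:cycles}--\ref{thm:cutoff} come from a single inequality, Proposition \ref{prop:hardy}. It says that the non-backtracking walk can send very little mass through the same edge in both directions. Its test function combines two known devices: slowly varying radial functions, as in Kahale's work \cite{Kahale}, and square roots of the law of the walk, as in Ozawa's \cite{Ozawa}.
\smallskip

\noindent{\bf Remark.} A bound $|B(o,t)|\ge c(d-1)^t$ with a fixed small $c$ follows from the Chebyshev polynomial argument used in \cite{NS}. It is analogous to a volume estimate of Li and Wang for manifolds \cite{LW}. Together with the description of the dissipative part in \cite{GKN}, it offers a second route to the Benjamini--Kozma conjecture, which we have not seen recorded. The point of Theorem \ref{thm:moore} is that the constant tends to $1$.
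\smallskip

Section \ref{sec:prelim} fixes notation. Sections \ref{sec:above} and \ref{sec:below} prove the two parts of Theorem \ref{thm:main}, and the latter also deduces Theorem \ref{thm:subgroups}. Section \ref{sec:hardy} establishes the Hardy inequality, and Section \ref{sec:ram} derives Theorems \ref{thm:cycles}--\ref{thm:cutoff} from it. We close with some questions.

\section{Preliminaries}\label{sec:prelim}

We collect here the standard facts about hyperbolic spaces and regular graphs that we use.

The pair $(X,\Gamma)$ is one of the following:
\begin{itemize}
\item the vertex set of a Cayley graph of a non-elementary hyperbolic group $\Gamma$;
\item the vertex set of $T_d$, $d\ge3$, with its automorphism group;
\item a rank one symmetric space of noncompact type with its isometry group.
\end{itemize}
A \emph{unimodular random subset} of $X$ is a random set $C\ni o$, whose points are at mutual distance at least some fixed $\kappa>0$, and which satisfies the Mass Transport Principle
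\[\E\sum_{y\in C}F(C,o,y)=\E\sum_{y\in C}F(C,y,o)\]
for every measurable $\Gamma$-invariant $F\ge0$ (compare \cite{Hut}). The orbit $Ho$ of a discrete subgroup $H<\Gamma$ is an example. In the first two cases, so is the class of $o$ in a $\Gamma$-invariant random partition. The principle survives conditioning on a $\Gamma$-invariant event, such as $\{\overline{\gr}(C)\le\sqrt\lambda\}$.

In Sections \ref{sec:above} and \ref{sec:below}, $K$ denotes constants that depend only on $X$ and $\kappa$ and may change from line to line. We have
\begin{equation}\label{eq:vol}
|C\cap B(x,r)|\le K\lambda^r\qquad(x\in X,\ r\ge0).
\end{equation}
Let $(y|z)_x=\frac12(\dist(x,y)+\dist(x,z)-\dist(y,z))$ be the Gromov product, extended to the boundary. There is $\delta\ge1$ such that, for $x,y\in X$, $\xi\in\partial X$ and $a,b,c\in X\cup\partial X$,
\begin{equation}\label{eq:hyp}
(a|b)_x\ge\min\{(a|c)_x,(c|b)_x\}-\delta,\qquad |(\xi|y)_x+(\xi|x)_y-\dist(x,y)|\le\delta .
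\end{equation}
Also, $y$ lies within $(x|z)_y+\delta$ of any geodesic from $x$ to $z$.

There are mutually equivalent, nonatomic probability measures $\nu_x$ on $\partial X$, with $\nu_o=\nu$ and $g_*\nu_x=\nu_{gx}$ for $g\in\Gamma$. Define the cocycle $\beta$ by $\frac{d\nu_y}{d\nu_x}(\xi)=\lambda^{-\beta_\xi(x,y)}$. After enlarging $\delta$,
\begin{equation}\label{eq:ps}
|\beta_\xi(x,y)-\dist(x,y)+2(\xi|y)_x|\le\delta,\qquad \nu_x\{\xi:(\xi|z)_x\ge r\}\le K\lambda^{-r}
\end{equation}
for $x,y,z\in X$, $r\ge0$ and almost every $\xi$. For Cayley graphs, \eqref{eq:vol} and \eqref{eq:ps} are due to Coornaert \cite{Coo}. In the other two cases $\nu_x$ is the harmonic measure seen from $x$, and $\beta$ is the Busemann cocycle. A \emph{horoball} centered at $\xi$ is a set $\{y:\beta_\xi(o,y)\le t\}$.

Graphs are simple, connected and $d$-regular, with $d\ge3$. We write $q=d-1$, and $A$ for the adjacency operator. Define polynomials by $Q_{-1}=0$, $Q_0=1$ and $Q_{s+1}(x)=xQ_s(x)-qQ_{s-1}(x)$. Since $Q_s(2\sqrt q\cos\vartheta)=q^{s/2}\sin((s+1)\vartheta)/\sin\vartheta$, we have
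\begin{equation}\label{eq:cheb}
|Q_s|\le(s+1)q^{s/2}\quad\text{on }[-2\sqrt q,2\sqrt q].
\end{equation}
By induction on $s$, the number of non-backtracking $s$-step continuations of a directed edge $(u,v)$, as a function of their endpoint, is
\begin{equation}\label{eq:nb}
Q_s(A)1_v-Q_{s-1}(A)1_u .
\end{equation}
Hence the non-backtracking paths of length $t\ge1$ from $o$ are counted by $(Q_t-Q_{t-2})(A)1_o$.

\section{Growth above the threshold}\label{sec:above}

This section proves Theorem \ref{thm:main}(a). For $x,y\in C$ put
\[b_n(x,y)=\lambda^{-\dist(x,y)/2}\,1_{\dist(x,y)\le n},\qquad P_n(x)=\sum_{y\in C}b_n(x,y).\]
We multiply kernels as matrices indexed by $C$. The exponent $1/2$ is what makes them almost supermultiplicative.

\begin{lem}\label{lem:conv}
For integers $N\ge1$ and $n\ge0$ we have $b_Nb_n\le KN^2\,b_{N+n}$ entrywise.
\end{lem}
\begin{proof}
Both sides vanish at $(x,z)$ if $\dist(x,z)>N+n$. Otherwise,
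\[(b_Nb_n)(x,z)\le\lambda^{-\dist(x,z)/2}\sum_{y\in C\cap B(x,N)}\lambda^{-(x|z)_y}.\]
In this sum $(x|z)_y\le N$. Fix a geodesic from $x$ to $z$ and an integer $0\le j\le N$. A point $y$ in the sum with $j\le(x|z)_y<j+1$ lies within $j+1+\delta$ of the initial segment of length $2N+1+\delta$ of the geodesic. By \eqref{eq:vol} there are at most $KN\lambda^j$ such points. Now sum over $j$.
\end{proof}

\begin{lem}\label{lem:jensen}
For every $N\geq 1$, with positive probability,
\[\liminf_{k\to\infty}\big((b_N^k1)(o)\big)^{1/k}\ge\E P_N(o).\]
\end{lem}
\begin{proof}
Let $(Y_i)$ be the walk on $C$ started at $o$, with transition probabilities $b_N(x,y)/P_N(x)$. Bias the law of $C$ by $P_N(o)$. Since $b_N$ is symmetric, the Mass Transport Principle shows that the bounded sequence $\log P_N(Y_i)$ is then stationary. By Birkhoff's theorem its averages converge almost surely to a random variable $U$. The mean of $U$ under the biased law is
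\[\frac{\E[P_N(o)\log P_N(o)]}{\E P_N(o)}\ge\log\E P_N(o).\]
By Jensen's inequality,
\[(b_N^k1)(o)=\E\Big[\prod_{i<k}P_N(Y_i)\,\Big|\,C\Big]\ge\exp\E\Big[\sum_{i<k}\log P_N(Y_i)\,\Big|\,C\Big].\]
So $\liminf_k\frac1k\log(b_N^k1)(o)\ge\E[U\mid C]$, and the right side is at least $\log\E P_N(o)$ with positive probability.
\end{proof}

\begin{thm}\label{thm:above}
Almost surely, $P_n(o)^{1/n}$ converges to $\max\{1,\overline{\gr}(C)/\sqrt\lambda\}$. On the event $\overline{\gr}(C)>\sqrt\lambda$, the growth of $C$ exists.
\end{thm}
\begin{proof}
Let $\alpha=\liminf_nP_n(o)^{1/n}$. This does not depend on the choice of root in $C$, since $P_n(x)\le\lambda^{r/2}P_{n+r}(y)$ when $\dist(x,y)\le r$. Take a rational $a$ with $\P(\alpha\le a)>0$, and condition on this event.

Lemma \ref{lem:conv} gives $b_N^k\le(KN^2)^kb_{kN}$. As $P_n$ increases with $n$, we have $\liminf_kP_{kN}(o)^{1/k}=\alpha^N$. Lemma \ref{lem:jensen} therefore yields
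\[\E P_N(o)\le KN^2a^N\qquad\text{for all }N\ge1.\]
By Markov's inequality and the Borel--Cantelli lemma, $\limsup_nP_n(o)^{1/n}\le a$. Since $a$ was arbitrary, $P_n(o)^{1/n}\to\alpha$ almost surely.

Let $V_n=|C\cap B(o,n)|$. The inequalities
\[\lambda^{-n/2}V_n\le P_n(o)\le1+\sqrt\lambda\sum_{j=1}^n\lambda^{-j/2}V_j\]
show that $\alpha=\max\{1,\overline{\gr}(C)/\sqrt\lambda\}$. Suppose $\alpha>1$. Fix $\varepsilon\in(0,1)$ and put $m=\lfloor(1-\varepsilon)n\rfloor$. Then $P_n(o)\le P_m(o)+\lambda^{-m/2}V_n$, and $P_m(o)=o(P_n(o))$. Hence $\liminf_nV_n^{1/n}\ge\alpha\lambda^{(1-\varepsilon)/2}$. Letting $\varepsilon\to0$ gives $\liminf_nV_n^{1/n}\ge\overline{\gr}(C)$.
\end{proof}

Homogeneity of $X$ played no role in this section. The same proof applies to the whole vertex set of any unimodular random graph that is $\delta$-hyperbolic and satisfies \eqref{eq:vol}. For trees with degrees at most $d$, it recovers the main theorem of \cite{AFH}.

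\section{Horoballs at and below the threshold}\label{sec:below}

We now prove Theorem \ref{thm:main}(b), and then Theorem \ref{thm:subgroups}.

Two points on a common horosphere around a typical $\xi$ are joined by a long arc, which avoids the rest of $C$ except near its ends. If horoballs contain infinitely many points, then there is an unlimited supply of such arcs. Concatenations of arcs can almost be recovered from their endpoints, and this forces growth strictly above $\sqrt\lambda$.

Condition on $\overline{\gr}(C)\le\sqrt\lambda$. Let $\xi$ have law $\nu_o$, independently of $C$, and write $\mathbf P,\mathbf E$ for the joint law. Applying the Mass Transport Principle to $\int F(C,\xi,x,y)\,d\nu_x(\xi)$ gives, for every invariant $F\ge0$,
\begin{equation}\label{eq:mtp}
\mathbf E\sum_{y\in C}F(C,\xi,o,y)=\mathbf E\sum_{y\in C}F(C,\xi,y,o)\,\lambda^{-\beta_\xi(o,y)}.
\end{equation}
Call $\xi$ \emph{recurrent} if some horoball centered at $\xi$ contains infinitely many points of $C$. Suppose, for a contradiction, that $p=\mathbf P(\xi\text{ is recurrent})>0$.

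We fix several constants. Put $\theta=p/(12\lambda^2)$. By \eqref{eq:ps} we can choose $D_0>0$ with
\begin{equation}\label{eq:D0}
\nu_x\{\xi:(\xi|z)_x\ge D_0-\delta\}\le\theta/4\qquad\text{for all }x,z\in X.
\end{equation}
Put $R=D_0+3\delta$. By \eqref{eq:hyp} and \eqref{eq:ps}, a given $z$ satisfies $(o|\xi)_z\le R$ with probability at most $K\lambda^{R-\dist(o,z)}$. This is summable over $z\in C$, because $\overline{\gr}(C)<\lambda$. So almost surely only finitely many $z\in C$ satisfy it.

Call $x\in C$ \emph{good} if $\xi$ is recurrent and every $z\in C$ with $(x|\xi)_z\le R$ lies within distance $D$ of $x$. Here $D$ is chosen so large that $\mathbf P(o\text{ is good})\ge p/2$. Finally, fix $D_1>\max\{D,\,2D_0+4\delta\}$.

\begin{lem}\label{lem:slab}
Almost surely, if $o$ is good, then infinitely many good points $y$ satisfy $|\beta_\xi(o,y)|\le1$.
\end{lem}
\begin{proof}
Let $n(x)$ be the number of good $y$ with $|\beta_\xi(x,y)|\le1$. Let every $y\in C$ send to every good $x$ the mass
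\[\frac{1}{n(x)\,(1+\beta_\xi(y,x)^2)},\]
where $1/\infty=0$. For each integer $j$, the sum of $1/n(x)$ over the good $x$ with $\beta_\xi(o,x)\in[j,j+1]$ is at most $1$.So $o$ sends out total mass at most $K$. By \eqref{eq:mtp}, if $o$ is good and $n(o)<\infty$, then almost surely
\[\sum_{y\in C}\frac{\lambda^{-\beta_\xi(o,y)}}{1+\beta_\xi(o,y)^2}<\infty.\]
The terms are bounded below on each horoball, so $\xi$ is not recurrent. This contradicts the goodness of $o$.
\end{proof}

\begin{lem}\label{lem:kernel}
For every integer $M\ge1$ there are an integer $L$ and a symmetric, invariantly defined kernel $k\ge0$ on $C\times C$ with the following properties.
\begin{enumerate}[(1)]
\item $\E\sum_yk(o,y)\ge3\theta M$.
\item $k(x,y)\le K\lambda^{-\dist(x,y)/2}$, and $k(x,y)=0$ unless $D_1\le\dist(x,y)\le L$.
\item For all $x,z\in C$, the sum of $k(x,y)$ over the $y$ with $(y|z)_x\ge D_0$ is at most $\theta M/2$.
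\item If $k(x,y)>0$ and $z\in C$ satisfies $(x|y)_z\le R-\delta$, then $z$ is within distance $D$ of $x$ or of $y$.
\end{enumerate}
\end{lem}
\begin{proof}
Given $\xi$ and $L$, join two good points $x,y$ when $|\beta_\xi(x,y)|\le2$ and $D_1\le\dist(x,y)\le L$. The degrees of this graph are at most some deterministic integer $\Delta\ge1$. We weight its edges in $\Delta$ rounds, starting from zero. In each round, add $1/\Delta$ to every edge whose two endpoints both currently have weighted degree less than $M$. Let $w_\xi(x,y)\in[0,1]$ be the final weights. All weighted degrees are at most $M+1\le2M$.

Call a good point \emph{unsaturated} if its weighted degree is less than $M$. An edge between unsaturated points has weight $1$, so such a point has fewer than $M$ unsaturated neighbors. Given $y$, consider the unsaturated $x$ with $|\beta_\xi(y,x)|\le1$ and $\dist(x,y)\le L/2$. Any two of them are adjacent or within distance $D_1$. So there are at most $M'=M+K\lambda^{D_1}$ of them.

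Let $n_L$ be the number of good $y\in B(o,L/2)$ with $|\beta_\xi(o,y)|\le1$. By \eqref{eq:mtp},
\[\mathbf E\big[n_L\,1_{o\text{ is unsaturated}}\big]\le\lambda M'.\]
By Lemma \ref{lem:slab}, $n_L\to\infty$ on the event that $o$ is good. Hence $\mathbf P(o\text{ is unsaturated})\to0$ as $L\to\infty$. Choose $L$ for which this probability is at most $p/4$. Then $\mathbf E\sum_yw_\xi(o,y)\ge pM/4$.

Define
\[k(x,y)=\int w_\xi(x,y)\,d(\nu_x\wedge\nu_y)(\xi),\]
where $\nu_x\wedge\nu_y$ has density $\min\{1,\lambda^{-\beta_\xi(x,y)}\}$ with respect to $\nu_x$. This density is at least $\lambda^{-2}$ where $w_\xi(x,y)>0$, which proves (1).

If $w_\xi(x,y)>0$, then $(\xi|y)_x\ge\dist(x,y)/2-2\delta\ge D_0$ by \eqref{eq:ps}. The first inequality and \eqref{eq:ps} give (2). If in addition $(y|z)_x\ge D_0$, then $(\xi|z)_x\ge D_0-\delta$. So the sum in (3) is at most $2M\cdot\theta/4$, by \eqref{eq:D0}.

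In (4), there is a $\xi$ for which both $x$ and $y$ are good. By \eqref{eq:hyp}, one of $(x|\xi)_z$ and $(y|\xi)_z$ is at most $R$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Take $k$ from Lemma \ref{lem:kernel}, with $M$ to be chosen at the end.

We first pass to a subset on which all degrees are large. Let $C_0=C$, and let $C_{i+1}$ consist of the $x\in C_i$ with $\sum_{y\in C_i}k(x,y)\ge\theta M$. Put $C'=\bigcap_iC_i$. As $k$ has finite range, $\sum_{y\in C'}k(x,y)\ge\theta M$ for every $x\in C'$.

Let $F(x,y)=k(x,y)$ if $x\in C_i\setminus C_{i+1}$ and $y\in C_i$ for some $i$, and let $F(x,y)=0$ otherwise. Then $\sum_yF(x,y)\le\theta M$. Moreover $k(x,y)\le F(x,y)+F(y,x)$ unless $x,y\in C'$. If $o\notin C'$ almost surely, the Mass Transport Principle would give $\E\sum_yk(o,y)\le2\theta M$, contrary to (1). So $o\in C'$ with positive probability, and we work on this event.

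A \emph{chain} is a sequence $o=x_0,x_1,\dots,x_m$ in $C'$ with $k(x_{i-1},x_i)>0$ for $1\le i\le m$ and $(x_{i-1}|x_{i+1})_{x_i}<D_0$ for $1\le i<m$. Its weight is $\prod_ik(x_{i-1},x_i)$. By (3), the chains with $m$ steps have total weight at least $(\theta M/2)^m$. By (2) and the triangle inequality, a single chain has weight at most $K^m\lambda^{-\dist(o,x_m)/2}$, and $\dist(o,x_m)\le mL$.

Next we bound the number of chains with a given endpoint $u=x_m$. We claim that
\begin{equation}\label{eq:chain}
(x_{i-1}|u)_{x_i}\le D_0+\delta\qquad(1\le i\le m).
\end{equation}
This is clear for $i=m$. If it holds for $i+1$, then
\[(x_{i+1}|u)_{x_i}=\dist(x_i,x_{i+1})-(x_i|u)_{x_{i+1}}>D_0+\delta.\]
Since $(x_{i-1}|x_{i+1})_{x_i}<D_0$, the claim for $i$ follows from \eqref{eq:hyp}.

Now fix $x=x_{i-1}$ and $u$. Let $y,y'$ be two possible values of $x_i$, with $\dist(x,y)\le\dist(x,y')$. By \eqref{eq:chain}, both $(y|u)_x$ and $(y'|u)_x$ are at least $\dist(x,y)-D_0-\delta$. So $(y|y')_x\ge\dist(x,y)-D_0-2\delta$, that is, $(x|y')_y\le R-\delta$. Apply (4) to the pair $x,y'$ and the point $y$. As $\dist(x,y)\ge D_1>D$, we get $\dist(y,y')\le D$. Thus $x_i$ has at most $K\lambda^D$ possible values, and at most $(K\lambda^D)^m$ chains end at $u$.

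Combining the three bounds,
\[P_{mL}(o)\ge\Big(\frac{\theta M}{K\lambda^D}\Big)^m\qquad\text{for all }m.\]
The constants $\theta$, $K$ and $D$ do not depend on $M$. For large $M$ the right side is at least $2^m$. By Theorem \ref{thm:above}, this contradicts $\overline{\gr}(C)\le\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subgroups}]
Apply Theorem \ref{thm:main}(b) to $C=Ho$. For almost every $\xi$, the function $h\mapsto\beta_\xi(o,ho)$ attains its minimum on $H$, and does so finitely many times. The minimizers are exactly the $h$ for which $h^{-1}\xi$ lies in
\[\mathcal F=\{\eta\in\partial X:\beta_\eta(o,h'o)\ge0\text{ for all }h'\in H\}.\]
So almost every orbit meets $\mathcal F$ in a finite nonempty set. The orbit relation therefore has a measurable transversal modulo null sets, and point stabilizers are finite almost everywhere. This is complete dissipativity.

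The transversal has positive measure, and $\nu$ has no atoms. Split it into two parts of positive measure and let $E$ be the $H$-saturation of one part. On a tree or a symmetric space, $x\mapsto\nu_x(E)$ is an $H$-invariant bounded harmonic function. It is nonconstant, since its boundary values are $1_E$.

For (i), write the graph as $H\backslash T_d$, where $H$ acts freely. The points of $Ho$ at distance $t$ from $o$ correspond to closed non-backtracking paths of length $t$. By \eqref{eq:cheb} and \eqref{eq:nb} there are at most $2(t+1)q^{t/2}$ of these, so $\overline{\gr}(Ho)\le\sqrt q$. This gives the harmonic function. The non-backtracking walk is the projection of the ray $(\xi_t)$ from $o$ to a $\nu$-random point $\xi$. The difference between $t$ and its distance from the start is
\[\max_{h\in H}\big(t-\dist(\xi_t,ho)\big)\le-\min_{h\in H}\beta_\xi(o,ho)<\infty.\]
The left side is a nondecreasing integer sequence, so it is eventually constant.

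For (ii), write the manifold as $H\backslash X$, with $H$ torsion-free. By the Elstrodt--Patterson--Sullivan--Corlette theorem \cite{Cor}, it has the same bottom of the spectrum as $X$ if and only if $\overline{\gr}(Ho)\le\sqrt\lambda$. This again gives the harmonic function. Suppose that $\dist(\xi_{t_i},h_i\xi_{t_i})\le r$ for some $h_i\in H\setminus\{1\}$ and $t_i\to\infty$. Then $\beta_\xi(o,h_io)\le r$. For almost every $\xi$, it follows that some $h_i$ occurs infinitely often, and hence fixes $\xi$. But only countably many boundary points are fixed by nontrivial elements of $H$.
\end{proof}

\section{A Hardy inequality for the non-backtracking walk}\label{sec:hardy}

From now on $G$ is a Ramanujan graph, finite or infinite, and $K$ depends only on $d$ unless we say otherwise. Put $t_*=\lfloor\log_q|G|\rfloor$, which is infinite if $G$ is. Let $(W_t)$ be the non-backtracking walk started at a vertex $o$. For a directed edge $e$, let $\bar e$ be its reversal and let $\pi_t(e)$ be the probability that the $t$-th step is $e$.

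On a tree, no edge is ever crossed in both directions by walks from $o$. The next result says that this remains nearly true in $G$.

\begin{prop}\label{prop:hardy}
Let $1\le N\le t_*/2$ be an integer, and put $\phi_N(e)=\sum_{N<t\le t_*-N}\pi_t(e)$. Then
\[\sum_e\min\{\phi_N(e),\phi_N(\bar e)\}\le\frac KN,\]
where the sum is over all directed edges.
\end{prop}
\begin{proof}
Let $\chi\colon\mathbb Z_{\ge0}\to[0,1]$ be finitely supported, with $\chi(0)=0$. Let $I$ be the set of $t\ge1$ with $\chi(t-1)=\chi(t)=1$, and put $\phi=\sum_{t\in I}\pi_t$. On the universal cover $T_d$, rooted at a lift of $o$, define
\[F(x)=\chi(|x|)\,\big(dq^{|x|-1}\big)^{-1/2},\]
where $|x|$ is the distance to the root. Then $\|F\|^2=\sum_t\chi(t)^2$ and $\langle AF,F\rangle=2\sqrt q\sum_t\chi(t)\chi(t+1)$, so
\begin{equation}\label{eq:tree}
2\sqrt q\,\|F\|^2-\langle AF,F\rangle=\sqrt q\sum_{t\ge0}(\chi(t+1)-\chi(t))^2.
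\end{equation}
For a vertex $v$ of $G$, let $f(v)$ be the $\ell^2$-norm of $F$ on the fibre over $v$. Thus $\|f\|=\|F\|$.

Fix $e=(u,v)$. Its lifts $(\tilde u,\tilde v)$ match the fibre over $u$ with the fibre over $v$. Consider the defect in the Cauchy--Schwarz inequality,
\[\Delta(e)=f(u)f(v)-\sum_{(\tilde u,\tilde v)}F(\tilde u)F(\tilde v).\]
We have $\sum_e\Delta(e)=\langle Af,f\rangle-\langle AF,F\rangle$. Such a defect can only decrease when we discard some coordinates of the two vectors. Keep only the lifts whose outer endpoint is at a distance $t\in I$ from the root.

On each of these lifts, the value of $F^2$ at the inner endpoint is $q$ times its value at the outer one. The outer values sum to $\phi(e)$ over the lifts pointing away from the root, and to $\phi(\bar e)$ over the others. Write $\{\phi(e),\phi(\bar e)\}=\{m,m+s\}$ with $s\ge0$. Then
\[\Delta(e)\ge\sqrt{(dm+qs)(dm+s)}-\sqrt q\,(2m+s)\ge(d-2\sqrt q)\,m,\]
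because the square root is at least $dm+\sqrt q\,s$. Together with \eqref{eq:tree}, this gives
\begin{equation}\label{eq:master}
(d-2\sqrt q)\sum_e\min\{\phi(e),\phi(\bar e)\}\le\sqrt q\sum_{t\ge0}(\chi(t+1)-\chi(t))^2+\langle Af,f\rangle-2\sqrt q\,\|f\|^2.
\end{equation}

If $G$ is infinite, then $\langle Af,f\rangle\le2\sqrt q\|f\|^2$. Take $\chi(t)=\min\{1,\,t/N,\,(2J-t)/J\}_+$ and let $J\to\infty$.

If $G$ is finite, take $\chi(t)=\min\{1,\,t/N,\,(t_*-t)/N\}_+$. The first term on the right of \eqref{eq:master} is $2\sqrt q/N$. Only the eigenvalue $d$ exceeds $2\sqrt q$, so the remaining terms contribute at most $d\,(\sum_vf(v))^2/|G|$. Finally,
\[\sum_vf(v)\le\sum_xF(x)=\sum_t\chi(t)\sqrt{dq^{t-1}}\le\frac KN\sum_{i\ge1}i\,q^{(t_*-i)/2}\le\frac{K\sqrt{|G|}}{N}.\qedhere\]
\end{proof}

\section{Cycles, growth and mixing in Ramanujan graphs}\label{sec:ram}

Each of the three remaining theorems rules out a different way of sending mass through an edge in both directions. We prove them in turn, and then show that the first two are sharp.

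\begin{proof}[Proof of Theorem \ref{thm:cycles}]
Here $K$ may also depend on $L$. Every vertex lies on at most $K$ cycles of length at most $L$. Let $c$ be such a cycle. Say that $W$ \emph{enters} $c$ at time $s$ if $W_s$ is a vertex of $c$, and either $s=0$ or the $s$-th step is not an edge of $c$. Let $\varepsilon_s(c)$ be the probability of this event. Then $\sum_c\varepsilon_s(c)\le K$.

After entering at a time $s\ge1$, the walk runs once around $c$ in either prescribed direction with probability at least $q^{-L}$. Hence, for an edge $e$ of $c$,
\[\sum_{s\ge N}\varepsilon_s(c)\le q^L\min\{\phi_N(e),\phi_N(\bar e)\}.\]
By Proposition \ref{prop:hardy}, $\sum_c\sum_{s\ge N}\varepsilon_s(c)\le K/N$.

If $W_t$ is on $c$, then the walk entered $c$ at some time $s\le t$ and has followed it since. So $\P(W_t\in c)\le2\sum_{s\le t}q^{s-t}\varepsilon_s(c)$, and
\[\sum_{t\ge2N}\P(W_t\in\mathcal C_L)\le4\sum_c\sum_{s\ge N}\varepsilon_s(c)+K\sum_{s<N}q^{s-2N}\le\frac KN.\]
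The sum over all $t$ is therefore also at most $K$.

Now lift the simple random walk to a walk $\tilde Z$ on $T_d$. Conditionally on $|\tilde Z_m|=t$, the vertex $Z_m$ has the law of $W_t$. The expected total time that $\tilde Z$ spends on any one sphere is at most $K$. Also $\P(|\tilde Z_m|\le am)\le Ke^{-am}$ for some $a=a(d)>0$. Therefore
\[\sum_{m\ge N}\P(Z_m\in\mathcal C_L)\le K\sum_{t>aN}\P(W_t\in\mathcal C_L)+Ke^{-aN}\le\frac KN.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moore}]
Call a non-backtracking path from $o$ \emph{rigid} if it is the only shortest path between its endpoints. Rigid paths of length $t$ end at distinct points of $S(o,t)$. So it is enough to show that the first $t$ steps of $W$ form a rigid path with probability at least $1-K/R$.

Paths of length at most $R$ are rigid, so assume $R<t\le t_*-R$. Put $N=R-1$. Let $\gamma$ be a non-rigid path of length $s\le t$ whose proper initial segments are all rigid, and let $e=(u,v)$ be its last edge. Then $s>R$, and $\gamma$ is determined by $e$.

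There is a shortest path $\gamma'\ne\gamma$ from $o$ to $v$, and its length lies in $[s-2,s]$. It does not end with $e$, since the shortest path to $u$ is unique. So $\gamma'$ followed by $\bar e$ is non-backtracking, and has length in $[s-1,s+1]\subset(N,t_*-N]$. The probability that $W$ begins with this path is at least $1/q$ times the probability that it begins with $\gamma$. Hence the latter is at most $q\min\{\phi_N(e),\phi_N(\bar e)\}$. Sum over $e$ and apply Proposition \ref{prop:hardy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
At time $t_*-j$ the walk is supported on at most $dq^{t_*-j-1}\le2q^{-j}|G|$ vertices, which gives the lower bound.

For the upper bound we may assume $j\ge2$. Put $N=\lfloor j/2\rfloor$. If $t_*<2N+2$, then \eqref{eq:cheb} and \eqref{eq:nb} give directly
\[D(t_*+j)\le K(t_*+j+1)\,q^{-(t_*+j)/2}\sqrt{|G|}\le Kjq^{-j/2}.\]
So assume $t_*\ge2N+2$, and put $t=t_*-N-1$.

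For each time $s$ and vertex $v$, choose an edge $e_s(v)$ that maximizes $\pi_s$ among the edges pointing into $v$. Call a non-backtracking path $(v_0,\dots,v_t)$ from $o$ \emph{principal} if its $s$-th step is $e_s(v_s)$ for all $N<s\le t$.

Let $e\ne e_s(v)$ point into $v$. A walk arriving along $e_s(v)$ may continue along $\bar e$, so $\pi_{s+1}(\bar e)\ge\pi_s(e)/q$. Hence the probability that $(W_0,\dots,W_t)$ is not principal is at most
\[q\sum_{N<s\le t}\sum_e\min\{\pi_s(e),\pi_{s+1}(\bar e)\}\le q\sum_e\min\{\phi_N(e),\phi_N(\bar e)\}\le\frac KN.\]

Let $\sigma(e)$ be the probability that $(W_0,\dots,W_t)$ is principal and ends with $e$. A principal path is determined by its endpoint and its first $N$ steps. So $\sigma(e)\le q^{N-t}\le q^{2N+2}/|G|$. The head and tail marginals $\sigma^+,\sigma^-$ of $\sigma$ thus have $\ell^2$-norm at most $Kq^N/\sqrt{|G|}$.

Run the walk for $s=j+N+1$ further steps, up to time $t_*+j$. By \eqref{eq:nb}, the principal paths contribute the measure
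\[q^{-s}\big(Q_s(A)\sigma^+-Q_{s-1}(A)\sigma^-\big)\]
to the law of $W_{t_*+j}$. As $G$ is not bipartite, \eqref{eq:cheb} applies on the orthogonal complement of the constants. So the $\ell^1$-distance from this measure to the constant measure of the same total mass is at most
\[K(s+1)\,q^{N-s/2}\le Kj\,q^{-j/4}.\]
Altogether $D(t_*+j)\le K/N+Kjq^{-j/4}\le K/j$.
\end{proof}

\begin{prop}\label{prop:sharp}
For each $d\ge3$ there is $c>0$ such that, for all large $N$, some infinite $d$-regular Ramanujan graph has the following properties. The ball $B(o,N)$ induces a tree, $\sum_{m\ge N}\P(Z_m\in\mathcal C_3)\ge c/N$, and $|S(o,N+2)|\le(1-c/N)\,dq^{N+1}$.
\end{prop}
\begin{proof}
Let $j$ be least with $q^j\ge N+3$, and take $N$ so large that $N>j$. For each vertex at depth $N-j$ in $T_d$, mark one descendant $v$ at depth $N$. Choose two children $v',v''$ of $v$. From each of them delete one child together with its descendants, and join $v'$ to $v''$. The resulting graph is $d$-regular, and $B(o,N)$ is a tree.

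A fraction $q^{-j}\ge1/(q(N+3))$ of $S(o,N)$ is marked, and marked vertices lie on triangles. The random walk first reaches $S(o,N)$ at a uniform point, and at a time at least $N$. The sphere $S(o,N+2)$ has lost a fraction $2q^{-j-2}$ of its points.

By the Schur test, it remains to find $f>0$ with $Af\le2\sqrt q\,f$. Put $f(o)=1$, and let the ratio of $f(x)$ to the value at the parent of $x$ be $(1+u(x))/\sqrt q$. We take $u=0$ at vertices whose subtrees were not modified. At a vertex $x\ne o$ with $q$ children, the equation $Af(x)=2\sqrt q\,f(x)$ reads
\[1/u(x)=1/\bar u-1,\]
where $\bar u$ is the mean of $u$ over the children. At $v'$ and $v''$ it reads $1/u=\sqrt q+1/(\sqrt q-1)$, which is at least $3$.

Define $u$ by these equations, working up from the marked vertices. Then $1/u(v)\ge2$. Each of the next $j$ steps replaces $1/u$ by $q/u-1$, so $1/u\ge q^j+1$ at depth $N-j$. Each later step lowers $1/u$ by $1$, so $u\le1/3$ at depth $1$. Hence $Af(o)\le\frac43\,d/\sqrt q\le2\sqrt q$.
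\end{proof}

\section{Further questions}

The proof of Theorem \ref{thm:main}(b) uses in an essential way that the Busemann cocycle is one-dimensional. In higher rank, the natural replacement for the bound $\overline{\gr}(Ho)\le\sqrt\lambda$ is temperedness.

\begin{que}
Let $H$ be a discrete subgroup of a higher rank semisimple Lie group $\Gamma$ such that $L^2(H\backslash\Gamma)$ is tempered. Must $H$ act completely dissipatively on the Furstenberg boundary?
\end{que}

Proposition \ref{prop:sharp} concerns infinite graphs, so it does not show that the rate in Theorem \ref{thm:cutoff} is sharp. Under a logarithmic girth assumption the decay is exponential \cite{NS}.

\begin{que}
Is $D(t_*+j)\le Ke^{-cj}$ for all finite non-bipartite $d$-regular Ramanujan graphs, with $c>0$ and $K$ depending only on $d$?
\end{que}

Finally, Theorem \ref{thm:subgroups} concerns the Patterson--Sullivan measure. On a general hyperbolic group this need not be in the class of the harmonic measure.

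\begin{que}
Let $G$ be a Schreier graph of a non-elementary hyperbolic group, with the same spectral radius as the corresponding Cayley graph. Must $G$ carry a nonconstant bounded harmonic function?
\end{que}

\end{document}
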